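\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\BR{\mathbb R}
\def\BZ{\mathbb Z}
\def\BH{\mathbb H}
\def\BK{\mathbb K}
\def\calC{\mathcal C}
\def\calE{\mathcal E}
\def\calO{\mathcal O}
\def\calU{\mathcal U}
\def\OO{\mathrm{O}}
\def\fg{\mathfrak g}
\def\tr{\mathrm{tr}\,}
\def\ord{\mathrm{ord}}

\begin{document}

\title{Non-orientable 3-manifolds are sufficiently large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact irreducible non-orientable 3-manifold is sufficiently large, with no restriction on projective planes. More generally, the fundamental group of a compact non-orientable 3-manifold either has order two or splits. It follows that a closed orientable irreducible 3-manifold with infinite fundamental group and an orientation-reversing involution is Haken, and that non-trivial strongly positive amphichiral knots are large. The main case is that of a hyperbolic lattice containing a point reflection. A dimension count and a parity argument show that its deformation space in $\mathrm{O}(3,2)$ is not compact, and we obtain an action on a tree from a curve going to infinity.
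\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Let $N$ be a compact irreducible 3-manifold. Our manifolds and involutions are smooth, and 3-manifolds are connected. An \emph{incompressible surface} is a compact, properly embedded, two-sided, $\pi_1$-injective surface without sphere components. Following Swarup \cite{Swa77}, we call $N$ \emph{sufficiently large} if finitely many successive cuts along incompressible surfaces reduce it to balls and copies of $P^2\times I$, where $P^2$ is the projective plane. For closed orientable manifolds this is the condition of being Haken, and it often fails.

This paper concerns non-orientable $N$. If $\partial N$ contains no projective plane, then $H_1(N)$ is infinite, and this provides a first surface to cut along \cite[Lemma~6.7]{Hem76}. Homology provides no such surface when $N$ is bounded by two projective planes and is doubly covered by a twice-punctured rational homology sphere. Swarup showed that many manifolds containing two-sided projective planes are sufficiently large. Both his homeomorphism theorem \cite{Swa77} and the description of mapping class groups by Kalliongis and McCullough \cite{KM92} take this condition as a hypothesis. As far as we know, it has remained open whether a non-orientable irreducible manifold can violate it. The same goes for the closely related question of whether a non-Haken hyperbolic manifold can have an orientation-reversing involution.

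We answer both questions. Recall that a group has \emph{property FA} if each of its actions on a simplicial tree fixes a point. We show that the only fundamental group of a compact non-orientable 3-manifold with property FA is $\BZ/2$ (Theorem~\ref{thm.group}). This extends Epstein's theorem that $\BZ/2$ is the only finite one \cite{Eps61}. The proof has two ingredients, both concerning the group $\OO(3,2)$.

The first is a construction of trees, given in Section~\ref{sec.tree} (Theorem~\ref{thm.tree}). Culler and Shalen \cite{CS83} obtain a tree from a curve of $\mathrm{SL}_2(\mathbb C)$-characters. For $\OO(3,2)$ their method yields only a two-dimensional building. We obtain a tree when the representations preserve time orientation and have an orbit of vectors with pairwise non-positive products.

The second is a proof that certain deformation spaces are not compact. Passing to the quotient by an orientation-reversing symmetry can raise the expected dimension of a character variety. Counts of this kind were made by Kapovich \cite{Kap94} for reflection groups in $\OO(4,1)$, and by Choi, Porti and Yoon \cite{CPY26} for $\mathrm{SL}_2(\mathbb C)$ and manifolds bounded by Klein bottles. In our setting, each isolated fixed point contributes one to the expected dimension (Lemma~\ref{lem.count}). This is not enough by itself, as a real variety of positive dimension may be compact. However, by Barbot's theorem \cite{Bar15} and Mostow rigidity, time reversal acts on the deformation space with exactly one fixed point. An argument of Conner and Floyd \cite{CF64} then rules out compactness. We state the resulting criterion in Section~\ref{sec.inv} (Theorem~\ref{thm.lattice}), derive its topological consequences there, and prove it in Section~\ref{sec.def}.

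Together with geometrization, these ingredients give the following (Theorem~\ref{thm.large}):
\begin{center}
Every compact irreducible non-orientable 3-manifold is sufficiently large.
\end{center}
They also show that a closed orientable irreducible 3-manifold with infinite fundamental group is Haken if it has an orientation-reversing involution (Corollary~\ref{cor.haken}). An application to knots is given in Appendix~\ref{sec.knots}.

In Corollary~\ref{cor.haken}, the involution cannot be replaced by an arbitrary periodic map. The four-fold cyclic branched cover of the figure-eight knot is hyperbolic and non-Haken (see \cite{Sca00}), and it inherits an orientation-reversing isometry from the knot. We also note that Theorem~\ref{thm.lattice} is in the spirit of Kapovich's conjecture \cite{Kap94} that deformations in $\OO(4,1)$ require an incompressible suborbifold. Our method needs positive expected dimension, so it does not decide that conjecture.

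\section{Negative orbits and trees}
\label{sec.tree}

In this section, we produce actions on trees from degenerating representations into $\OO(3,2)$. We equip $\BR^5$ with the forms
$$\langle u,v\rangle=u_1v_1+u_2v_2+u_3v_3-u_4v_4-u_5v_5,\qquad \omega(u,v)=u_4v_5-u_5v_4 .$$
The form $\omega$ is non-zero on each negative definite plane, so it orients these planes. They form a connected space. Hence an element of $\OO(3,2)$ either preserves all of these orientations or reverses all of them. In the first case we call it \emph{time-preserving}.

\subsection{Toy example: four null vectors}

Consider $x^\pm=e_4\pm e_1$ and $y^\pm=e_5\pm e_2$. The only non-zero products among them are $\langle x^+,x^-\rangle=\langle y^+,y^-\rangle=-2$. The rescalings $t^{\pm a}x^\pm$ and $t^{\pm b}y^\pm$ preserve these products and are parametrized by a plane with coordinates $(a,b)$. The two coordinate directions can be told apart, because
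$$\omega(x^++x^-,\,y^++y^-)>0,\qquad \omega(y^++y^-,\,x^++x^-)<0 .$$
So a time-preserving symmetry cannot exchange them, and it acts on the line obtained by collapsing one direction. Below we assemble pieces of such planes into a contractible 2-complex and collapse one direction in each piece.

\subsection{General construction}

Let $\BK$ be the field of convergent real Laurent series in $t$, and let $\ord$ denote the order of vanishing at $0$. We view elements of $\BK$ as functions of small $t>0$.

\begin{theorem}\label{thm.tree}
Let $\rho\colon\Gamma\to \OO(3,2;\BK)$ be a representation, and let $X\subset\BK^5$ be an orbit that spans $\BK^5$. Suppose that
\begin{itemize}
\item[(a)] each $\rho(\gamma)$ is time-preserving for small $t>0$, and
\item[(b)] for all $x,y\in X$, one has $\langle x,y\rangle\le0$ for small $t>0$.
\end{itemize}
If $\Gamma$ has property FA, then no trace $\tr\rho(\gamma)$ has a pole at $t=0$.
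\end{theorem}

The complex that we use is a variant of the tight span of Isbell and Dress. The retraction in Lemma~\ref{lem.contr} is due to Dress \cite{Dre84}. For cell structures on tight spans of integer metrics see \cite{Lan13}, and for the two-dimensional case see \cite{Hir09}.

For $x,y\in X$ and $f\colon X\to\BR$, put
$$\beta(x,y)=-2\,\ord\langle x,y\rangle\in2\BZ\cup\{-\infty\},\qquad \sigma_f(x,y)=f(x)+f(y)-\beta(x,y).$$
Let $P$ be the convex set of functions $f$ with $\sigma_f\ge0$. A pair $(x,y)$, possibly with $x=y$, is \emph{tight} at $f$ if $\sigma_f(x,y)=0$; we then call $y$ a \emph{partner} of $x$. Write $x_f=t^{f(x)/2}x$. By (b), whenever $\langle x,y\rangle\neq0$ we have
\begin{equation}\label{eqn.gram}
\langle x_f,y_f\rangle=-c_{xy}(t)\,t^{\sigma_f(x,y)/2},
\end{equation}
where $c_{xy}$ is a power series independent of $f$, with $c_{xy}(0)>0$.

For $f\in P$, let $f^*(x)=\sup_y(\beta(x,y)-f(y))$. Since $X$ spans, $-\infty<f^*\le f$. The function $f_0(x)=-2\min_i\ord(x_i)$ belongs to $P$, and it is at finite sup-distance from each of its $\Gamma$-translates.

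\begin{lemma}\label{lem.contr}
There is $f_1\in P$ such that
$$E=\{f\in P \mid f=f^*,\ \|f-f_1\|_\infty<\infty\}$$
is non-empty, $\Gamma$-invariant, and contractible in the sup-metric.
\end{lemma}

\begin{proof}
For $f\in P$, the function $qf=(f+f^*)/2$ lies in $P$ and satisfies $qf\le f$. Hence $(qf)^*\ge f^*$ and $qf-(qf)^*\le (f-f^*)/2$. So the iterates $q^kf$ decrease pointwise to some $pf\in P$, and $(pf)^*\ge\lim (q^kf)^*=pf$. Thus $p$ retracts $P$ onto $\{f=f^*\}$. Like $q$, it is $\Gamma$-equivariant and does not increase sup-distances. Take $f_1=pf_0$. Then $E$ is invariant, and $p((1-s)f+sf_1)$ contracts it.
\end{proof}

Let $|r|_2\in[0,1]$ denote the distance from a real number $r$ to $2\BZ$.

\begin{lemma}\label{lem.two}
For $f\in E$, the function $|f|_2$ takes at most two values, and every $x\in X$ has a partner at $f$.
\end{lemma}

\begin{proof}
Since the finite values of $\beta$ are even,
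\begin{equation}\label{eqn.parity}
\sigma_f(x,y)\ge\big|\,|f(x)|_2-|f(y)|_2\,\big| .
\end{equation}
Suppose that the values of $|f|_2$ at $x_1,x_2,x_3$ differ pairwise by more than $3\epsilon>0$. As $f=f^*$, there are $y_i$ with $\epsilon_i=\sigma_f(x_i,y_i)<\epsilon$. By \eqref{eqn.parity}, $\sigma_f>\epsilon$ on $\{x_i,y_i\}\times\{x_j,y_j\}$ for $i\ne j$. Put
$$u_i=t^{-\epsilon_i/4}\big((x_i)_f+(y_i)_f\big).$$
By \eqref{eqn.gram}, as $t\to0$ each $\langle u_i,u_i\rangle$ stays below a negative constant, while $\langle u_i,u_j\rangle\to0$ for $i\ne j$. So the $u_i$ span a negative definite 3-space for small $t$, which is impossible.

It follows that the finite values of $\sigma_f$ lie in finitely many classes modulo 2. Hence the infimum $\inf_y\sigma_f(x,y)=0$ is attained.
\end{proof}

We call the integer-valued elements of $E$ \emph{vertices}. For vertices, write $g\le g'$ if, at every $x$ where they differ, $g(x)$ is even and $g'(x)=g(x)\pm1$. This is a $\Gamma$-invariant partial order. Along a chain $g_0<\dots<g_m$, the value at each point changes at most once.

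\begin{lemma}\label{lem.complex}
\begin{enumerate}
\item Given a chain and $x\in X$, there is $y$ such that $(x,y)$ is tight at every member of the chain. In particular, the values at $x$ and $y$ are both constant, or change at the same step in opposite directions.
\item The convex hulls of chains triangulate $E$ as a complex of dimension at most 2. Along a chain $g_0<g_1<g_2$, the value at every point changes.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the value at $x$ changes between two consecutive members. Take a partner $y$ at the member where this value is larger. Since the other member lies in $P$, the value at $y$ changes in the opposite direction at that step. So the pair is tight throughout. If the value at $x$ is constant and even, take a partner $y$ at $g_m$. Then $g_m(y)$ is even, so the value at $y$ is constant. If the value at $x$ is constant and odd, argue likewise with $g_0$.

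(2) By (1), the convex hull of a chain lies in $E$. For $0<s<1$, let $\theta_s(r)$ be the even integer nearest to $r$ if $|r|_2<s$, and the odd integer nearest to $r$ otherwise. This function is non-decreasing and satisfies $\theta_s(2k-r)=2k-\theta_s(r)$ for $k\in\BZ$. So composition with $\theta_s$ preserves $P$ and preserves tight pairs. By Lemma~\ref{lem.two}, $\theta_sf$ is a vertex for every $f\in E$. These vertices form a finite chain, and $f=\int_0^1\theta_sf\,ds$.

Conversely, let $f=\sum\lambda_ig_i$ be a convex combination of a chain, with all $\lambda_i>0$. At the points where $g_{i-1}$ and $g_i$ differ, $|f|_2$ equals $\lambda_i+\dots+\lambda_m$. At the points where no change occurs, it equals $0$ or $1$. Thus $\theta_sf=g_i$ on an interval of length $\lambda_i$, and $f$ determines the chain and the weights. Lemma~\ref{lem.two} shows that $m\le2$, and that every value changes if $m=2$.

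It remains to compare topologies. If $\|f-f'\|_\infty\le\epsilon$, then $\theta_sf=\theta_sf'$ unless $s$ is within $\epsilon$ of a value of $|f|_2$. So the barycentric coordinates of $f$ and $f'$ are within $8\epsilon$ in the $\ell^1$-norm. In the other direction, if their carriers share a vertex, then $\|f-f'\|_\infty$ is at most this $\ell^1$-distance. So the sup-metric induces the usual metric topology of a simplicial complex, which has the same homotopy type as the CW topology.
\end{proof}

For an edge $e$ with midpoint $m$, let $A_e\subset X$ be the set where its two ends differ, and let $B_e=X\setminus A_e$. No pair in $A_e\times B_e$ is tight at $m$, since $m$ is integral exactly on $B_e$.

Suppose that $B_e\neq\emptyset$. By Lemma~\ref{lem.complex}(1), there are pairs $(x,y)$ in $A_e$ and $(x',y')$ in $B_e$ that are tight at $m$. By \eqref{eqn.gram}, the vectors
$$u=x_m+y_m,\qquad u'=x'_m+y'_m$$
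span a negative definite plane for small $t$. We define the \emph{sign} of $e$ to be the sign of $\omega(u,u')$ for small $t$. To see that it is independent of the pairs, interpolate linearly between two choices of $(u,u')$. By (b), both squared norms stay below a negative constant, and the product of the two vectors tends to $0$ uniformly. So the plane remains negative definite. By (a), signs are $\Gamma$-invariant. Edges with $B_e=\emptyset$ have no sign.

\begin{lemma}\label{lem.sign}
Let $e,e'$ be edges. Suppose that a pair $(x,y)$ in $A_e\cap B_{e'}$ and a pair $(x',y')$ in $B_e\cap A_{e'}$ are tight at both midpoints. Then $e$ and $e'$ have opposite signs. In particular, each triangle of $E$ has exactly one positive edge.
\end{lemma}

\begin{proof}
Let $h$ run over the segment in $P$ between the two midpoints. The two pairs stay tight. On $\{x,y\}\times\{x',y'\}$, the function $\sigma_h$ is positive at both ends of the segment, hence uniformly positive along it. So for small $t$, the vectors $x_h+y_h$ and $x'_h+y'_h$ span a negative definite plane for every $h$, and $\omega$ has constant sign on them. The definitions of the signs of $e$ and $e'$ use these vectors in opposite orders.

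In a triangle $g_0<g_1<g_2$, this applies to $g_0g_1$ and $g_1g_2$ by Lemma~\ref{lem.complex}(1). The edge $g_0g_2$ has no sign by Lemma~\ref{lem.complex}(2).
\end{proof}

Let $Y\subset E$ be the graph formed by all the vertices and the positive edges.

\begin{lemma}\label{lem.forest}
Every component of $Y$ is a tree.
\end{lemma}

\begin{proof}
Fix a vertex $f$. The numbers $\lim_{t\to0}\langle x_f,y_f\rangle$ define a symmetric form on the real vector space with basis $X$. Let $V$ be the quotient by its radical, and write $\bar x$ for the image of $x$. Then $V$ has dimension at most 5 and negative index at most 2. The vectors $\bar x$ and $\bar y$ are non-orthogonal exactly when $(x,y)$ is tight at $f$. In particular, $\bar x\ne0$.

Let $e=\{f,g\}$ be an edge with a sign. Split $A_e$ into
$$D=\{x\mid g(x)=f(x)-1\},\qquad U=\{x\mid g(x)=f(x)+1\}.$$
Since $g\in P$, every partner at $f$ of a point of $D$ lies in $U$. By Lemma~\ref{lem.complex}(1), every point of $U$ has a partner in $D$, so that $D\ne\emptyset$, and every point of $B_e$ has a partner in $B_e$. Thus $D$ spans a totally isotropic subspace $\delta\subset V$ orthogonal to $B_e$. As the span of $B_e$ contains a negative vector, $\delta$ is a line. The same facts give
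$$U=\{x\mid \bar x\not\perp\delta\},\qquad D=\{x\mid\bar x\in\delta\}.$$
In particular, $\delta$ determines $e$.

Let $e'=\{f,g'\}$ be a different edge with a sign, with data $D',U',\delta'$. Suppose that $\delta\perp\delta'$. Since $\delta\ne\delta'$, we get $D\subset B_{e'}$ and $D'\subset B_e$. Take $x\in D$, and take $y\in B_{e'}$ such that $(x,y)$ is tight at $f$ and $g'$. Then $y\in U$, so the pair is tight at $g$ as well. Exchanging the roles of $e$ and $e'$ gives a second pair. By Lemma~\ref{lem.sign}, the two edges have opposite signs.

Hence, if both edges are positive, then $\delta\not\perp\delta'$ and $D\subset U'$. This says that a value which increases from $g$ to $f$ increases again from $f$ to $g'$. So along any path in $Y$ without backtracking, the value at some point increases strictly, and the path cannot close up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.tree}]
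Mark the midpoints of the edges not in $Y$, and join the two marked points in each triangle by a segment. This gives a $\Gamma$-invariant family of disjoint tracks in the sense of Dunwoody \cite{Dun85}, and its complement deformation retracts onto $Y$. Orient each edge towards its larger vertex. The two marked edges of a triangle $g_0<g_1<g_2$ either both start at $g_0$ or both end at $g_2$. So the tracks are co-oriented, in a $\Gamma$-invariant way.

Since $E$ is simply connected, the graph dual to the tracks is a tree. The group $\Gamma$ acts on it without inversions, and its vertices are the components of $Y$. By property FA, $\Gamma$ preserves one such component. By Lemma~\ref{lem.forest} and property FA again, $\Gamma$ fixes some $f\in E$. As $X$ is an orbit, $f$ is constant, so $\beta$ is bounded above.

Let $\mathbb A\subset\BK$ be the discrete valuation ring of convergent power series, and let $L$ be the $\mathbb A$-module generated by $X$. Pairing with a basis chosen from $X$ embeds $L$ in $t^{-k}\mathbb A^5$ for some $k$. Thus $L$ is free of rank 5. It is $\Gamma$-invariant, so all traces lie in $\mathbb A$.
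\end{proof}

\section{Orientation-reversing involutions and splittings}
\label{sec.inv}

In this section, we state a numerical criterion for a hyperbolic lattice to split, and we apply it to non-orientable 3-manifolds.

Let $\Gamma$ be a cocompact lattice in $\OO^+(3,1)=\mathrm{Isom}(\BH^3)$. Fix a torsion-free, orientation-preserving subgroup $\Gamma_0$ of finite index. Let $W$ be a self-dual finite-dimensional real representation of $\Gamma$ with no non-zero $\Gamma_0$-invariant vectors. Restriction to $\Gamma_0$ is injective on cohomology, so Poincar\'e duality gives $H^i(\Gamma;W)=0$ for $i\ne1,2$.

Suppose that $\Gamma$ acts properly and cocompactly on a contractible cell complex, and that the stabilizer $\Gamma_c$ of each cell $c$ fixes it pointwise. Equivariant cochains compute $H^*(\Gamma;W)$, so
\begin{equation}\label{eqn.euler}
\dim H^1(\Gamma;W)-\dim H^2(\Gamma;W)=-\sum_c(-1)^{\dim c}\dim W^{\Gamma_c},
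\end{equation}
where $c$ runs over the orbits of cells. We denote this number by $d(\Gamma)$ when $W=\BR^{3,1}$. If $\Gamma$ preserves orientation, then $d(\Gamma)=0$ by duality.

\subsection{Toy example: reflection groups}

Let $\Gamma$ be the reflection group of a compact Coxeter polyhedron with $m$ faces. There are $3m-6$ edges and $2m-4$ vertices, so
$$d(\Gamma)=4-3m+2(3m-6)-(2m-4)=m-4,$$
as in \cite{Kap94}. If $m=4$, any two generators generate a finite group, and $\Gamma$ has property FA. If $m>4$, some two faces are not adjacent, and the Coxeter presentation displays $\Gamma$ as a non-trivial amalgam. So these groups split exactly when $d(\Gamma)>0$.

\subsection{General case}

One of these implications holds for every lattice. We prove it in Section~\ref{sec.def}.

\begin{theorem}\label{thm.lattice}
A cocompact lattice $\Gamma\subset\OO^+(3,1)$ with $d(\Gamma)>0$ does not have property FA.
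\end{theorem}

\begin{lemma}\label{lem.count}
Let $\calO$ be a closed orientable hyperbolic 3-orbifold whose singular set is a possibly empty union of disjoint circles. Let $\tau$ be an orientation-reversing involution of $\calO$ with exactly $k<\infty$ fixed points, none of them singular. Then the orbifold group $\Gamma=\pi_1(\calO/\tau)$ is a cocompact lattice with $d(\Gamma)=k$.
\end{lemma}

\begin{proof}
By Mostow rigidity, the holonomy of $\Gamma^+=\pi_1(\calO)$ extends to $\Gamma\to\OO^+(3,1)$. Elements outside $\Gamma^+$ act by $-1$ on $H_3(\Gamma^+;\BR)$, so their images reverse orientation. In particular, the extension is injective.

We apply \eqref{eqn.euler} to the smooth action of $\Gamma$ on the universal cover of $\calO$. By Smith theory, a lift of $\tau$ that fixes a point fixes only that point. So its centralizer in $\Gamma$ is finite. A reflection in a plane has infinite centralizer in a cocompact lattice. The image of our lift is therefore a point reflection, conjugate to $\mathrm{diag}(-1,-1,-1,1)$.

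Thus $\dim(\BR^{3,1})^{\Gamma_c}$ equals $1$ at the $k$ fixed points, $2$ along the singular circles, and $4$ elsewhere. The underlying space of $\calO/\tau$ has Euler characteristic $k/2$, and the circles contribute nothing. Hence $d(\Gamma)=-(4\cdot k/2-3k)=k$.
\end{proof}

From now on we use Perelman's geometrization theorem freely.

\begin{theorem}\label{thm.group}
Let $N$ be a compact non-orientable 3-manifold. If $\pi_1(N)$ has property FA, then $\pi_1(N)\cong\BZ/2$.
\end{theorem}

\begin{proof}
Put $\Gamma=\pi_1(N)$, and let $\widetilde N$ be the orientable double cover. If $H^1(\widetilde N;\BZ)\neq0$, the deck transformation has an eigenvector $\pi_1(\widetilde N)\to\BZ$. Its kernel is normal in $\Gamma$, with infinite virtually cyclic quotient. This contradicts property FA. So $b_1(\widetilde N)=0$, and $\partial\widetilde N$ consists of spheres.

Capping them off gives a rational homology sphere $M$ with an orientation-reversing involution $\tau$, and $\Gamma$ is the orbifold group of $M/\tau$. The fixed set of $\tau$ is finite. It is non-empty, since the Lefschetz number is 2.

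If $\Gamma$ is finite, then it has order two by \cite{Eps61}. Suppose that it is infinite. By Stallings' theorem it has one end, so $M$ is irreducible and aspherical. If $M$ is not geometric, its JSJ tori can be chosen $\tau$-invariant \cite[Theorem~8.6]{MS86}. Then $\Gamma$ acts on the dual tree without a fixed point, a contradiction. If $M$ is hyperbolic, then Lemma~\ref{lem.count} and Theorem~\ref{thm.lattice} give a contradiction.

In the five remaining geometries, $\tau$ preserves a geometric structure \cite[Theorem~2.1]{MS86}. Nil and $\widetilde{\mathrm{SL}}_2$ have no orientation-reversing isometries. For $\BH^2\times\BR$ and Sol, the full isometry group acts transitively on a line, so $\Gamma$ acts cocompactly and isometrically on that line. In the Euclidean case, $M$ is the Hantzsche--Wendt manifold, whose linear holonomy is diagonal. Some lift of $\tau$ has linear part $-I$, so all linear parts in $\Gamma$ are diagonal, and again $\Gamma$ acts cocompactly on a line. In each of these three cases $\Gamma$ maps onto $\BZ$ or onto the infinite dihedral group, contradicting property FA.
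\end{proof}

We call an incompressible surface in a 3-manifold $Q$ \emph{essential} if $\pi_1(Q)$ acts on its dual tree without a fixed point. If $Q$ is compact and irreducible and $\pi_1(Q)$ does not have property FA, then $Q$ contains a connected essential surface. This is the standard construction by transversality and compression, and it does not require orientability; see \cite[Lemma~6.5]{Hem76} and \cite[Section~2.3]{CS83}.

\begin{corollary}\label{cor.haken}
Let $M$ be a closed orientable irreducible 3-manifold with infinite fundamental group. If $M$ has an orientation-reversing involution $\tau$, then $M$ is Haken.
\end{corollary}

\begin{proof}
The fixed set of $\tau$ consists of points and surfaces. Suppose that it contains a surface $F$. Since $M$ is aspherical, Smith theory shows that the components of the preimage of $F$ in the universal cover are planes. Then $F$, or the boundary of its regular neighborhood, is incompressible.

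Otherwise, remove invariant balls around the fixed points and let $N$ be the quotient by $\tau$. By Theorem~\ref{thm.group}, $\pi_1(N)$ acts on a tree without a fixed point. So does its index two subgroup $\pi_1(M)$.
\end{proof}

\begin{theorem}\label{thm.large}
Every compact irreducible non-orientable 3-manifold $N$ is sufficiently large.
\end{theorem}

\begin{proof}
We follow the classical construction of hierarchies, using Theorem~\ref{thm.group} to supply the surfaces. We need two standard facts about a compact irreducible 3-manifold $Q$; given the Poincar\'e conjecture, they are contained in \cite{Eps61}, \cite{Liv63} and \cite[Chapter~10]{Hem76}.
\begin{itemize}
\item If $Q$ is non-orientable and $\pi_1(Q)\cong\BZ/2$, then $Q\cong P^2\times I$.
\item If $F\ne S^2$ is a component of $\partial Q$ and $\pi_1(F)\to\pi_1(Q)$ is an isomorphism, then $Q\cong F\times I$.
\end{itemize}

By Haken's finiteness theorem \cite[Chapter~13]{Hem76}, we can cut $N$ along closed essential surfaces until no piece contains one. The pieces are irreducible. Let $Q$ be a piece other than a ball or $P^2\times I$. If $Q$ is orientable, then it has a boundary component of positive genus, so $b_1(Q)>0$. If it is not, Theorem~\ref{thm.group} applies. In both cases $Q$ contains a connected essential surface $\Sigma$, and necessarily $\partial\Sigma\ne\emptyset$.

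Cut $Q$ along $\Sigma$, and call a boundary component \emph{new} if it meets a cut made in $Q$. Then cut along compressing discs of new components for as long as possible. This terminates, since each cut lowers the sum of $(2-\chi)^2$ over the boundary components. The union of the new components has connected image $C$ in $Q$, and $\Sigma\subset C$.

Each resulting piece $Q'$ has a new boundary component $F$. If $F$ is a sphere, then $Q'$ is a ball. Otherwise, push $F$ into $Q'$ to obtain a closed incompressible surface $F'\subset Q$ disjoint from $C$. It is not essential. So it separates $Q$, and $\pi_1(F')\to\pi_1(R)$ is an isomorphism for one side $R$. The other side carries $\pi_1(Q)$. It must therefore meet the essential surface $\Sigma$, and so it contains $C$. It follows that $R$ contains $Q'$ minus a collar of $F$. As $\pi_1(Q')$ injects into $\pi_1(Q)$, the map $\pi_1(F)\to\pi_1(Q')$ is an isomorphism, and $Q'\cong F\times I$. If $F\ne P^2$, this product is reduced to a ball by cuts along vertical annuli and discs.
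\end{proof}

\section{Deformations in $\OO(3,2)$}
\label{sec.def}

In this section, we prove Theorem~\ref{thm.lattice}. Let $\Gamma\subset\OO^+(3,1)$ be a cocompact lattice, and let $\rho_0\colon\Gamma\to\OO(3,2)$ be the inclusion that fixes $e_5$. We write $\calC$ for the connected component of $\rho_0$ in $\mathrm{Hom}(\Gamma,\OO(3,2))$. By continuity, all representations in $\calC$ are time-preserving.

Let $G$ be the identity component of $\OO(3,2)$ and $\fg$ its Lie algebra. Let $J=\mathrm{diag}(1,1,1,1,-1)$ be time reversal. The matrices $\pm I,\pm J$ centralize $\rho_0$ and represent the four components of $\OO(3,2)$. In particular, conjugation by $J$ induces an involution $\iota$ of
$$Z=\calC/G .$$

\subsection{The Fuchsian component}

For $\gamma\in\Gamma$ of infinite order, let $\gamma^\pm\in S^2=\partial\BH^3$ be its attracting and repelling points. The next theorem is due to Barbot \cite{Bar15}. For lattices with torsion, see Beyrer and Kassel \cite[Theorem~1.3 and Section~1.3]{BK25}.

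\begin{theorem}\label{thm.barbot}
Every $\rho\in\calC$ is $P_1$-Anosov with negative limit set. In particular, $\rho(\Gamma)$ is discrete, and there is a continuous map $\xi$ from $S^2$ to the non-zero null vectors of $\BR^5$ such that
\begin{itemize}
\item $\langle\xi(a),\xi(b)\rangle<0$ for $a\ne b$,
\item $\rho(\gamma)\xi(a)$ is a multiple of $\xi(\gamma a)$, and
\item if $\gamma$ has infinite order, then $\rho(\gamma)$ has a unique eigenvalue of largest modulus, which is simple and has eigenvector $\xi(\gamma^+)$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem.comp}
Let $\rho\in\calC$, and let $W$ be the span of $\xi(S^2)$.
\begin{enumerate}
\item $\rho(\gamma)\xi(a)$ is always a positive multiple of $\xi(\gamma a)$.
\item Either $W=\BR^5$, or $\rho$ is $G$-conjugate to $\rho_0$.
\item $\rho$ preserves no non-zero totally isotropic subspace.
\item The centralizer of $\rho(\Gamma_0)$ in $\OO(3,2)$ is $\{\pm I\}$ if $W=\BR^5$, and $\{\pm I,\pm J\}$ if $\rho=\rho_0$.
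\end{enumerate}
Consequently, $G$ acts freely on $\calC$, and $[\rho_0]$ is the only fixed point of $\iota$ in $Z$.
\end{lemma}

\begin{proof}
(1) The sign of the multiple is independent of $a$, so it is a character of $\Gamma$. On an element of infinite order it is the sign of the top eigenvalue, which is constant on $\calC$ and positive at $\rho_0$. Such elements generate $\Gamma$.

(2) Let $r$ be the dimension of the radical of $W$, and let $W'$ be the quotient by this radical. Then $\dim W'\le5-2r$. Since $\xi$ embeds $S^2$ in the projectivized null cone of $W'$, we have $\dim W'\ge4$. Hence $r=0$.

Suppose that $\dim W=4$. A torus contains no 2-sphere, so the signature of $W$ is not $(2,2)$. After conjugation, $W=\BR^{3,1}$. By (1), $\rho$ acts on $W$ through $\OO^+(3,1)$. Being time-preserving, it fixes $e_5$. It is faithful because $\Gamma$ acts faithfully on $S^2$. Its image is discrete and has virtual cohomological dimension 3, so it is a cocompact lattice. By Mostow rigidity, $\rho$ is conjugate to $\rho_0$. Multiplying by one of $\pm I,\pm J$, we can take the conjugating element in $G$.

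(3) For $\gamma$ of infinite order, an invariant subspace $L$ either contains $\xi(\gamma^+)$ or lies in $\xi(\gamma^-)^\perp$. Since $\Gamma$ acts minimally on $S^2$, either $W\subset L$ or $L\subset W^\perp$. By (2), $L$ cannot be non-zero and totally isotropic.

(4) A centralizing element has every $\xi(\gamma^+)$ as an eigenvector, and hence every $\xi(a)$. The eigenvalue is continuous in $a$ and takes finitely many values, so it is constant. Thus the element acts by $\pm1$ on $W$ and by $\pm1$ on $W^\perp$.

The action is free because $-I,\pm J\notin G$. Finally, if $J\rho J=g\rho g^{-1}$ with $g\in G$, then $g^{-1}J\ne\pm I$ centralizes $\rho$. So $[\rho]=[\rho_0]$ by (2) and (4).
\end{proof}

Fix a finite symmetric generating set $S$ of $\Gamma$. Let $\calU\subset\OO(3,2)^S$ be the open set of tuples that preserve no non-zero totally isotropic subspace. It contains $\calC$.

Conjugation by $G$ is proper on $\calU$, and its orbits there are closed in $\OO(3,2)^S$; compare \cite{JM87}. Indeed, suppose that $\phi_k\to\phi$, that $g_k\to\infty$, and that $g_k\phi_kg_k^{-1}$ is bounded. By the Cartan decomposition, we may assume that
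$$g_k=\mathrm{diag}(e^{a_k},e^{b_k},1,e^{-b_k},e^{-a_k}),\qquad a_k\ge b_k\ge0,$$
in a Witt basis. Along a subsequence, $a_k-b_k\to\infty$ or $b_k\to\infty$. Then $\phi$ preserves the span of the last basis vector or of the last two, so $\phi\notin\calU$.

\begin{lemma}\label{lem.compact}
If $\Gamma$ has property FA, then $Z$ is compact.
\end{lemma}

\begin{proof}
We first show that each trace function is bounded on $\calC$. Suppose that $\tr\rho(\gamma_1)$ is not, and fix $\gamma_0$ of infinite order. Consider the pairs $(\rho,v)$ where $\rho\in\calC$ and $v\ne0$ is an eigenvector for the top eigenvalue of $\rho(\gamma_0)$. They form a semialgebraic set. The curve selection lemma \cite{Mil68}, applied at infinity, gives an arc $(\rho_t,v_t)$ in this set with coordinates in $\BK$, along which $\tr\rho_t(\gamma_1)$ has a pole.

Let $X\subset\BK^5$ be the orbit of $v_t$. Its pairwise products are non-positive by Lemma~\ref{lem.comp}(1). For small $t$, the representation $\rho_t$ is not conjugate to $\rho_0$. So the orbit of $v_t$ spans $\BR^5$, by Lemma~\ref{lem.comp}(2) and minimality. Hence some five vectors of $X$ have non-zero determinant in $\BK$. This contradicts Theorem~\ref{thm.tree}.

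We now deduce compactness by the standard argument with minimal vectors \cite{RS90}. In each $G$-orbit in $\calC$, choose $\rho$ minimizing $\|\rho\|^2=\sum_{s\in S}\tr(\rho(s)\rho(s)^T)$. The symmetric matrix $\mu=\sum_s[\rho(s),\rho(s)^T]$ lies in $\fg$ because $S=S^{-1}$. The derivative of $\|\rho\|^2$ under conjugation in the direction $\mu$ is $2\tr\mu^2$, so $\mu=0$.

Suppose that a sequence of such minimizers has $\|\rho_k\|\to\infty$. After passing to a subsequence, $\rho_k(s)/\|\rho_k\|\to A_s$, where the $A_s$ are not all zero and $\sum_s[A_s,A_s^T]=0$. Since traces are bounded, every non-empty word in the $A_s$ has trace zero. So the $A_s$ generate a nilpotent algebra. Let $\pi$ be the Euclidean projection onto their common kernel. Then
$$0=\tr\Big(\pi\sum_s[A_s,A_s^T]\Big)=\sum_s\|\pi A_s\|^2 .$$
Thus the Euclidean complement of the common kernel is invariant. It is non-zero, so by nilpotence it contains a non-zero vector of the common kernel, which is absurd. Hence the minimizers are bounded, and $Z$ is compact.
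\end{proof}

\subsection{Dimension estimate}

An involution of a closed manifold of positive dimension cannot have exactly one fixed point \cite{CF64}. Since $Z$ may be singular, we need a version of this fact for zero sets.

\begin{lemma}\label{lem.parity}
Let $\iota$ be an involution of a manifold $B$, and let $\calE\to B$ be an equivariant vector bundle. Let $\psi$ be an equivariant section such that
\begin{itemize}
\item[(a)] $\psi^{-1}(0)$ is compact and contains exactly one fixed point $z_0$, and
\item[(b)] $\iota$ acts by $-1$ on the kernel and on the cokernel of $d\psi_{z_0}$.
\end{itemize}
Then $\dim B\le\operatorname{rank}\calE$.
\end{lemma}

\begin{proof}
Suppose that $d=\dim B-\operatorname{rank}\calE>0$. Linearize $\iota$ and trivialize $\calE$ equivariantly near $z_0$. Write $T^\pm$ and $\calE^\pm$ for the eigenspaces of $\iota$ in the tangent space and in the fiber. By (b), $d\psi_{z_0}$ maps $T^+$ isomorphically onto $\calE^+$, so $\dim T^--\dim\calE^-=d$. Choose a linear map $T^-\to\calE^-$ whose sum with $d\psi_{z_0}$ is surjective. Multiply it by an invariant cutoff function and add it to $\psi$. This does not change $\psi$ on the fixed set, so (a) still holds. Now $z_0$ is a transverse zero.

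The non-transverse zeros form a compact subset of the locus where $\iota$ acts freely. Choose finitely many equivariant sections, compactly supported in that locus, which span the fibers over this subset. By Sard's theorem, adding a small generic combination of them makes $\psi$ transverse to zero.

The zero set is now a closed $d$-manifold on which $\iota$ fixes only $z_0$. Remove an invariant ball around $z_0$ and take the quotient. We obtain a compact manifold with boundary $\BR P^{d-1}$, over which the double cover $S^{d-1}\to\BR P^{d-1}$ extends. If $w$ is the mod 2 class of this cover, then $w^{d-1}$ must vanish on the fundamental class of the boundary. But it does not.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.lattice}}

Suppose that $\Gamma$ has property FA, so that $Z$ is compact. We describe $Z$ as a zero set to which Lemma~\ref{lem.parity} applies, with $\dim B-\operatorname{rank}\calE=d(\Gamma)$.

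Take a finite presentation $\langle S\mid R\rangle$ of $\Gamma$. Since $\Gamma$ is virtually the group of a closed aspherical manifold, $\pi_2$ of the presentation complex is a finitely generated $\Gamma$-module. Represent a finite set $T$ of generators by identities
\begin{equation}\label{eqn.identity}
\prod_j w_j\,r_j^{\epsilon_j}\,w_j^{-1}=1,\qquad r_j\in R,\quad \epsilon_j=\pm1,
\end{equation}
in the free group on $S$. For $\phi\in\calU$, define $\delta_\phi\colon\fg^R\to\fg^T$ by letting the component of $\delta_\phi(z)$ at \eqref{eqn.identity} be $\sum_j\epsilon_j\,\mathrm{Ad}\,\phi(w_j)\,z_{r_j}$. For $\rho\in\calC$, the cellular cochain complex
\begin{equation}\label{eqn.cochain}
\fg\longrightarrow\fg^S\longrightarrow\fg^R\overset{\delta_\rho}{\longrightarrow}\fg^T
\end{equation}
computes $H^i(\Gamma;\fg_\rho)$ for $i\le2$. Its first map is the derivative of conjugation, and its second is the derivative of $\phi\mapsto(\phi(r))_{r\in R}$.

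By Lemma~\ref{lem.comp}(4), $\fg_\rho$ has no non-zero $\Gamma_0$-invariant vectors. So
$$\dim\ker\delta_\rho=\dim\fg^S-\dim\fg-\big(\dim H^1(\Gamma;\fg_\rho)-\dim H^2(\Gamma;\fg_\rho)\big),$$
and \eqref{eqn.euler} applies to $\fg_\rho$. The dimension of the invariants of a finite group is an average of traces, so it is constant in a connected family. Therefore $\dim\ker\delta_\rho$ is constant on $\calC$.

Let $\calU'\subset\calU$ consist of those $\phi$ that have trivial stabilizer in $G$, lie in no component of $\mathrm{Hom}(\Gamma,\OO(3,2))$ other than $\calC$, and are such that all eigenvalues of $\phi(r)$, for $r\in R$, are at distance less than $1/2$ from $1$. This is an open neighborhood of $\calC$, invariant under $G$ and $J$. The quotient $B=\calU'/G$ is a manifold containing $Z$, and $\iota$ extends to it. The adjoint action turns $\fg^R$ and $\fg^T$ into equivariant vector bundles over $B$, which we equip with $\iota$-invariant metrics. Then $\delta$ is an equivariant bundle map, and
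$$\ell(\phi)=(\log\phi(r))_{r\in R}$$
is an equivariant section with zero set $Z$. Expanding \eqref{eqn.identity} to first order in $\ell$ gives
\begin{equation}\label{eqn.quad}
|\delta\ell|\le C|\ell|^2
\end{equation}
near the compact set $Z$, for some constant $C>0$.

Since $\delta$ has constant rank on $Z$, there is $c>0$ such that all non-zero eigenvalues of $\delta^*\delta$ on $Z$ exceed $2c^2$. Shrink $B$ to an invariant neighborhood of $Z$ on which \eqref{eqn.quad} holds, $|\ell|<c/C$, and the eigenspaces of $\delta^*\delta$ with eigenvalue less than $c^2$ add up to a smooth subbundle $\calE$ extending $\ker\delta|_Z$. Let $\psi$ be the orthogonal projection of $\ell$ to $\calE$. At a zero of $\psi$ we have
$$c|\ell|\le|\delta\ell|\le C|\ell|^2,$$
which forces $\ell=0$. So $\psi^{-1}(0)=Z$, and hypothesis (a) of Lemma~\ref{lem.parity} holds with $z_0=[\rho_0]$, by Lemma~\ref{lem.comp}.

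By \eqref{eqn.cochain}, the kernel and cokernel of $d\psi_{z_0}$ are $H^1(\Gamma;\fg_{\rho_0})$ and $H^2(\Gamma;\fg_{\rho_0})$, with $\iota$ acting through $\mathrm{Ad}\,J$. We have
$$\fg_{\rho_0}=\mathfrak{so}(3,1)\oplus\BR^{3,1},$$
and $\mathrm{Ad}\,J$ is $+1$ on the first summand and $-1$ on the second. By Calabi--Weil rigidity \cite{Wei62}, $H^1(\Gamma_0;\mathfrak{so}(3,1))=0$. By duality, $H^2(\Gamma_0;\mathfrak{so}(3,1))=0$ as well, and both vanishings pass to $\Gamma$. So the kernel and cokernel are $H^1(\Gamma;\BR^{3,1})$ and $H^2(\Gamma;\BR^{3,1})$, and hypothesis (b) holds. Lemma~\ref{lem.parity} now gives
$$d(\Gamma)=\dim B-\operatorname{rank}\calE\le0,$$
which proves the theorem. \qed

\appendix

\section{Strongly positive amphichiral knots}
\label{sec.knots}

In this appendix, we apply Lemma~\ref{lem.count} with a non-empty singular set. A knot is \emph{strongly positive amphichiral} if it can be placed in $\BR^3\setminus\{0\}$ so as to be invariant under $\tau(x)=-x$. It is \emph{large} if its exterior contains a closed incompressible surface that is not boundary-parallel.

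Choi, Porti and Yoon \cite{CPY26} show that such a symmetric knot has an $\mathrm{SL}_2(\mathbb C)$-character variety of dimension greater than one, and hence is large, provided that an associated non-orientable manifold has a representation with suitable irreducibility properties. For largeness, no such assumption is needed.

\begin{theorem}
Every non-trivial strongly positive amphichiral knot $K$ is large.
\end{theorem}

\begin{proof}
Non-trivial torus knots are chiral and satellite knots are large, so we may assume that $K$ is hyperbolic. By Thurston's Dehn filling theorem, the orbifold $\calO$ with underlying space $S^3$ and cone angle $2\pi/n$ along $K$ is hyperbolic for large $n$. The involution $\tau$ acts on it with the two non-singular fixed points $0$ and $\infty$. By Lemma~\ref{lem.count} and Theorem~\ref{thm.lattice}, $\pi_1(\calO/\tau)$ acts on a tree without a fixed point. So does $\pi_1(\calO)$, and hence so does the knot group.

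A meridian acts with finite order, so it fixes a point. We can therefore choose the dual essential surface in the exterior of $K$ to miss a meridian. This surface is closed or has meridional boundary. In the second case the meridian is a boundary slope whose filling is $S^3$, and \cite[Theorem~2.0.3]{CGLS87} provides a closed incompressible surface that is not boundary-parallel.
\end{proof}

\end{document}
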